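\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\hR}{\widehat R}
\newcommand{\hS}{\widehat S}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ech}{ech}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}

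\title{Noetherian operators and the isomorphism problem for singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two ideals generated in degree at most $d$ in $n$ variables, over a field of characteristic zero, define isomorphic singularities as soon as their truncations of order $d^{2^{O(n)}}$ are isomorphic.
We prove this for arbitrary ideals, allowing non-isolated singularities and embedded components, and show that the order is optimal up to the implied constant.
The proof measures the obstruction to lifting an isomorphism by Noetherian operators.
As a consequence, analytic isomorphism of algebraic singularities can be decided in doubly exponential space.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in local algebraic geometry is the \emph{isomorphism problem}: given two systems of polynomial equations vanishing at the origin, decide whether they define the same singularity up to a local change of coordinates.

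The information that symbolic and numerical methods extract at a point comes in finite pieces.
Let $R=\KK[x_1,\dots,x_n]$, let $\mm$ be the ideal of the origin, and let $\hR=\KK[[x_1,\dots,x_n]]$.
The kernel of a Macaulay matrix of an ideal $I$ is a truncated local dual space, which is dual to an algebra $R/(I+\mm^N)$.
At an isolated solution these spaces stabilize, and a basis of the limit is a set of Noetherian operators for the primary component \cite{CHKL}.
At a point of a positive-dimensional variety, for instance an embedded point, they never stabilize.
One would still like to know how many Macaulay matrices are needed before the singularity is determined.

\begin{definition}\label{def:lifting}
Let $I,J\subseteq\mm$ be ideals.
An integer $c$ is a \emph{lifting order} for $(I,J)$ if, for every $s\ge0$, every $\KK$-algebra isomorphism $R/(I+\mm^{s+c})\to R/(J+\mm^{s+c})$ agrees modulo $\mm^s$ with an isomorphism $\hR/I\hR\to\hR/J\hR$.
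\end{definition}

In particular, the two singularities are then isomorphic if and only if their truncations modulo $\mm^c$ are.
For isolated complete intersection singularities such orders come from the theory of finite determinacy \cite{Mather}.
Related results are in \cite{CS} and, for curves, in the recent paper \cite{HS}.
However, an ideal of positive dimension is finitely determined only if it defines an isolated complete intersection singularity \cite{GP}.
For example, $(x^2)$ and $(x^2+y^N)$ agree modulo $\mm^N$ for every $N$, so a general bound has to involve the degrees of both ideals.

Strong Artin approximation \cite{Artin69,BDLD} shows that the isomorphism type is decided by some truncation depending only on these degrees and on $n$; see also \cite{vdD}.
Lascar \cite{Lascar} proved that the approximation function is recursive.
Little more is known about its size in the published literature (see the survey \cite{RondSurvey}), and it need not be linear in $s$ \cite{RondLin}.
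To our knowledge no explicit bound was available for the isomorphism problem of general singularities.

\medskip

Our main result gives such a bound and determines its true order of growth.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property.
If $\KK$ has characteristic $0$ and $I,J\subseteq\mm$ are generated in degree at most $d$, where $d\ge2$, then $d^{2^{Cn}}$ is a lifting order for $(I,J)$.
\end{theorem}

No hypothesis is placed on the singular loci or on the associated primes.
The bound is polynomial in $d$ when $n$ is fixed.
It cannot be improved to $d^{2^{o(n)}}$, even for $s=0$ (Proposition~\ref{prop:lower}).
It yields an algorithm for the isomorphism problem over $\mathbb C$ or $\mathbb R$ that runs in doubly exponential space, while the problem is hard for exponential space (Corollary~\ref{cor:complexity}).

The proof is a Newton iteration.
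If an approximate isomorphism has an error $h$ of order $N$, it can be improved provided that $h$ lies, up to higher order, in a certain module $T$ of trivial deformations.
For a non-isolated singularity $T$ has infinite codimension, so this is not automatic.
We describe $T$ by Noetherian operators along its associated primes, embedded ones included, and show that each operator applied to $h$ vanishes to order almost $2N$.
This reduces to a question about orbits in a jet space of doubly exponential dimension, where elimination theory would cost one more exponential.
We avoid that cost by showing that the orbits have equations whose degree is polynomial in the dimension of the jet space.

\medskip

Section~\ref{sec:prelim} collects degree bounds and constructs the Noetherian operators.
Section~\ref{sec:orbits} treats equations of orbits.
Section~\ref{sec:estimate} proves the estimate on $h$ and deduces Theorem~\ref{thm:main}.
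Section~\ref{sec:complexity} contains the lower bound and the consequences for complexity.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\KK$ has characteristic $0$.
We call a quantity \emph{controlled} if it is at most $d^{2^{Cn}}$ for an absolute constant $C$.
If $a$ is controlled then so is $a^{2^{O(n)}}$, and in particular so is any power of $a$ whose exponent is polynomial in $n$.
We fix column vectors $f,g\in R^p$ of degree at most $d$ whose entries generate $I$ and $J$.
We may assume $1\le p\le(d+1)^n$, so that $p$ is controlled.

\subsection{Degree bounds}\label{ssec:bounds}

We use the following standard facts.
In (B1) and (B2) the field is algebraically closed.
\begin{enumerate}
\item[(B1)] An irreducible affine variety of degree $e$ is the zero set of polynomials of degree at most $e$, and these generate its ideal at every smooth point. Linear projection does not increase degrees, and B\'ezout's inequality holds \cite{Heintz,Mumford}.
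\item[(B2)] An ideal in $k$ variables generated in degree at most $e$, with $e\ge3$, contains the $e^k$-th power of its radical \cite{Kollar}.
\item[(B3)] Consider ideals and matrices of controlled degree and size in $O(n)$ variables, over any field of characteristic $0$. Their Gr\"obner bases for any term order, and generators of their syzygies, colons and saturations, have controlled degree \cite{Hermann,Dube}. If such an ideal is homogeneous, then its regularity is controlled, and hence so is the sum of the degrees of its associated primes \cite[\S3, Prop.~3.6]{BM}.
\end{enumerate}
Fact (B3) extends to a submodule of $R^b$ with $b$ controlled.
Indeed, one replaces the $i$-th basis vector by $y_1^iy_2^{b-i}$ and adds the ideal $(y_1,y_2)^{b+1}$.

\begin{lemma}[Artin--Rees]\label{lem:AR}
Let $b$ be controlled and let $W\subseteq\hR^b$ be generated by polynomial vectors of controlled degree.
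There is a controlled $c_1\ge1$, depending only on the bounds, such that $W\cap\mm^{s+c_1}\hR^b\subseteq\mm^sW$ for all $s$.
\end{lemma}

\begin{proof}
Homogenize the generators with a variable $x_0$, and take a Gr\"obner basis for a graded order that prefers higher powers of $x_0$.
It dehomogenizes to a standard basis \cite{Lazard}.
By (B3), the module of lowest-degree forms of $W$ is therefore generated in a controlled degree $c_1$.
Now cancel lowest-degree forms successively.
\end{proof}

\subsection{Contact equivalence}

Two surjections from a finite free module onto the same module over a local ring differ by an automorphism of the free module.
In particular, two $p$-tuples generating the same ideal of a local ring differ by an invertible matrix.
Applying the first statement to cotangent spaces shows that any isomorphism $R/(I+\mm^N)\to R/(J+\mm^N)$ is induced by an automorphism $x\mapsto\varphi(x)$ of $\hR$.
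By the second, there is then a matrix $A\in\GL_p(\hR)$ with
\[
A\cdot f(\varphi)\equiv g \pmod{\mm^N}.
\]
Our task is to turn this congruence into an equality.

For a vector $F\in\hR^p$ define
\[
T(F):=\{(\eta+B)F\}, \qquad \eta=\textstyle\sum_i\eta_i\partial_i,\quad \eta_i\in\hR,\quad B\in\hR^{p\times p}.
\]
Let $T_0(F)$ be the submodule where all $\eta_i$ lie in $\mm$.
These modules are compatible with changes of coordinates and with multiplication by invertible matrices.
The class of $F$ modulo $\mm^{\rho+1}$ determines $T(F)$ modulo $\mm^\rho$ and $T_0(F)$ modulo $\mm^{\rho+1}$.
We use the same notation over other coefficient rings and in other variables.
We write $T\subseteq R^p$ for the polynomial version of $T(g)$, which is generated in degree at most $d$.

\subsection{Noetherian operators}\label{ssec:NO}

Let $P\in\Ass(R^p/T)$ and $S:=R/P$.
Given $\rho\ge1$ and new variables $\eps=(\eps_1,\dots,\eps_n)$, consider the Taylor map
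\[
\tau_P\colon R^p\longrightarrow\bigl(S[\eps]/(\eps)^\rho\bigr)^p,\qquad h\longmapsto h(x+\eps).
\]
The target is a free $S$-module.
The $S[\eps]$-submodule generated by $\tau_P(T)$ is the column span of a Macaulay matrix $\Gamma_P$ over $S$, with entries of degree at most $d$.
Let $\Delta_P\neq0$ be a nonzero minor of $\Gamma_P$ of maximal size.
Cramer's rule gives a square matrix $\Pi_P$ over $S$ such that
\begin{equation}\label{eq:cramer}
\Pi_P\Gamma_P=0,\qquad \Delta_Py-\Pi_Py\in\operatorname{im}\Gamma_P\quad\text{for all }y.
\end{equation}
If $\rho$ is controlled, then so are the sizes and degrees of these matrices.
The rows of $\Pi_P\circ\tau_P$ are differential operators $R^p\to S$.

Operators of this kind describe any submodule \cite{CRS,CCR}.
We need a quantitative version.

\begin{proposition}\label{prop:NO}
Let $\KK$ be algebraically closed.
\begin{enumerate}
\item The primes in $\Ass(R^p/T)$ have controlled number and degree, and they are generated in controlled degree.
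\item For all $\rho$ beyond a controlled bound, $h\in T$ if and only if $\Pi_P\tau_P(h)=0$ for every $P\in\Ass(R^p/T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The number and degrees are controlled by (B3), applied to the homogenization of the ideal that encodes $T$.
Let $\mathfrak a$ be generated by the equations of $\VV(P)$ given by (B1), and let $\delta\notin P$ be a Jacobian minor of these equations of size $\operatorname{codim}P$.
Then $P=\mathfrak a:\delta^\infty$, so (B3) applies again.

(2) By \eqref{eq:cramer}, $\Pi_P\tau_P(h)=0$ means that $\tau_P(h)$ lies in the $\kappa(P)[\eps]$-span of $\tau_P(T)$.
So the vectors killed by all the operators form a submodule $T'\supseteq T$.
If $T'\neq T$, choose $h\in T'$ whose class modulo $T$ has prime annihilator $P$.
Then $P\in\Ass(R^p/T)$ and $h\in W:=T:P$.
The module $W$ is generated in controlled degree.

The map $R\to Q:=\kappa(P)[[\eps]]$ given by $x\mapsto x+\eps$ is flat.
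If $\rho$ exceeds the constant of Lemma~\ref{lem:AR} for $WQ$, then
\[
h(x+\eps)\in WQ\cap\bigl(TQ+(\eps)^\rho Q^p\bigr)\subseteq TQ+(\eps)WQ.
\]
Hence $h$ vanishes in $(W/T)\otimes_RQ/(\eps)=(W/T)_P$.
This is impossible, because its annihilator is $P$.
\end{proof}

\begin{example}
For the Whitney umbrella $g=x^2-y^2z$ we have $T=(x,y^2,yz)=(x,y)\cap(x,y^2,z)$.
Membership in $T$ is tested by the operator $1$ along the $z$-axis and the operator $\partial_y$ at the origin.
So embedded primes of $T$ already occur for reduced irreducible hypersurfaces.
\end{example}

Noetherian operators also detect approximate membership; compare \cite{CRJ}.
Write $\hS:=\hR/P\hR$, which is zero if $P\not\subseteq\mm$.

\begin{lemma}\label{lem:detect}
Let $\rho$ be controlled and as in Proposition~\ref{prop:NO}, and for each $P$ let $\sigma_P\in S\setminus\{0\}$ have controlled degree.
There is a controlled $b$ with the following property.
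If $h\in\hR^p$ and all entries of $\sigma_P\Pi_P\tau_P(h)$ lie in $\mm^{s+b}\hS$ for every $P$, then $h\in T(g)+\mm^s\hR^p$.
\end{lemma}

\begin{proof}
View $\operatorname{coker}\Gamma_P$ as an $R$-module through $x\mapsto x+\eps$.
Write $\bigoplus_P\operatorname{coker}\Gamma_P=R^a/W$, using the $\eps$-monomials as generators.
By Proposition~\ref{prop:NO}(1), $a$ is controlled and $W$ is generated in controlled degree.
The map $h\mapsto(\sigma_P\Delta_P\tau_P(h))_P$ is $R$-linear, and it lifts to a matrix $\beta\colon R^p\to R^a$ of controlled degree.
By Proposition~\ref{prop:NO}(2) we have $\beta^{-1}(W)=T$, and this persists after completion.

Modulo $(\eps)^\rho$ we have $(x)^{s+b}\subseteq(x+\eps)^{s+b-\rho}$.
So the hypothesis and \eqref{eq:cramer} give $\beta(h)\in W\hR+\mm^{s+b-\rho}\hR^a$.
Apply Lemma~\ref{lem:AR} to $\operatorname{im}\beta+W$, and take $b=\rho+c_1$.
We obtain $\beta(h)\in\beta(\mm^s\hR^p)+W\hR$, as required.
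\end{proof}

\section{Equations of orbits via adjunction and interpolation}\label{sec:orbits}

In this section $\KK$ is algebraically closed.

\subsection{Unipotent groups}

An orbit of a unipotent group can be reached from the ambient space by cutting with one hypersurface at a time.
Naive substitution multiplies the degrees at each step.
The following proof makes them add instead, by the algebraic form of the extension theorem of Ohsawa and Takegoshi \cite{OT}.

\begin{theorem}\label{thm:unipotent}
Let $U\subseteq\GL_D(\KK)$ be a unipotent algebraic group.
The ideal of every orbit $O\subseteq\KK^D$ is generated by polynomials of degree at most $D^2$.
\end{theorem}

\begin{proof}
Choose coordinates in which $U$ is unitriangular, so that $U$ acts on the quotient $\Aff^j$ with coordinates $x_1,\dots,x_j$.
Let $O_j\subseteq\Aff^j$ be the image of $O$.
The stabilizer of a point of $O_{j-1}$ acts on the line above it by a connected group of translations.
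Hence either $O_j=O_{j-1}\times\Aff^1$, in which case we call $x_j$ \emph{free}, or $O_j$ is the graph of a regular function $p_j$ on $O_{j-1}$.

Put $X_j:=O_j\times\Aff^{D-j}$, so that $X_0=\Aff^D$ and $X_D=O$.
Each $X_j$ is closed, and is an affine space whose coordinates are some of the $x_i$.
Let $\omega_{X_j}$ be the wedge of the differentials of these coordinates.
If $x_j$ is not free, then $X_j$ is the hypersurface $F_j:=x_j-p_j=0$ in $X_{j-1}$, and $\omega_{X_j}$ is the residue of $\omega_{X_{j-1}}/F_j$, up to sign.
It suffices to extend each $F_j$ to a polynomial of degree at most $D^2$.

\emph{Step 1: the derivatives of $p_j$.}
Let $z_1,\dots,z_r$ be the free coordinates on $O_j$, where $r<D$, and put $\omega=dz_1\wedge\dots\wedge dz_r$.
The group $U$ preserves $\omega$, because units on affine space are constant and $U$ has no characters.
Consider the functions $\omega(\eta_1,\dots,\eta_r)$ on $O_j$, for $\eta_i\in\operatorname{Lie}U$.
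They span a finite-dimensional $U$-module, which is nonzero by transitivity.
This module contains a nonzero invariant, that is, a nonzero constant.
So $\omega(\Xi)=1$ for some $\Xi\in\bigwedge^r\operatorname{Lie}U$, and therefore
\[
\frac{\partial p_j}{\partial z_i}=(dz_1\wedge\dots\wedge dz_{i-1}\wedge dx_j\wedge dz_{i+1}\wedge\dots\wedge dz_r)(\Xi).
\]
The right side is a combination of $r\times r$ determinants of linear forms in $x_1,\dots,x_{j-1}$.
Thus $dF_j=dx_j-\sum_iq_i\,dz_i$ on $X_{j-1}$, where the $q_i$ are polynomials of degree less than $D$.

\emph{Step 2: poles at infinity.}
For $X=X_{j-1}$, let $\overline X$ be a resolution of the closure of $X$ in $\mathbb P^D$ that is an isomorphism over $X$.
Let $H$ be the pullback of the hyperplane at infinity.
It is nef and big, and its support is $\overline X\setminus X$.
Let $E$ be a component of $H$, of multiplicity $e$.
As sections of $\Omega^1(\log E)$, the forms $dx_i$ have poles of order at most $e$ along $E$.
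By Step 1, $dF_j$ has a pole of order at most $De$.
In characteristic $0$, a function with a pole has the same pole order as its differential in $\Omega^1(\log E)$.
Similarly, $\omega_X$ has an ordinary pole of order at most $De+1$.
Hence
\begin{equation}\label{eq:poles}
\operatorname{div}F_j\ge-DH,\qquad \operatorname{div}\omega_X\ge-(D+1)H.
\end{equation}

\emph{Step 3: extension.}
For any $X=X_i$, put
\[
W_s(X):=\{\phi\in\KK[X]:\phi\,\omega_X\in H^0(\overline X,K_{\overline X}+sH)\}.
\]
This space does not depend on the choice of $\overline X$.
Suppose that $X=X_{j-1}$ and $Y=X_j\neq X$, and choose $\overline X$ so that the closure $\overline Y$ is smooth.
For $s\ge1$, Kawamata--Viehweg vanishing \cite[Thm.~4.3.1]{Lazarsfeld} gives $H^1(\overline X,K_{\overline X}+sH)=0$.
So the residue map
\[
H^0(\overline X,K_{\overline X}+\overline Y+sH)\longrightarrow H^0(\overline Y,K_{\overline Y}+sH)
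\]
is surjective.
Given $\psi\in W_s(Y)$, lift $\psi\,\omega_Y$ to a form $\pm\phi\,\omega_X/F_j$ in the source, with $\phi\in\KK[X]$ and $\phi|_Y=\psi$.
Since $\operatorname{div}F_j\ge\overline Y-DH$, we have $\phi\in W_{s+D}(X)$.

By \eqref{eq:poles}, $F_j\in W_{2D+1}(X_{j-1})$.
After at most $D-1$ extensions we reach an element of $W_{D^2+D+1}(\Aff^D)$.
This is the space of polynomials of degree at most $D^2$.
\end{proof}

\subsection{Contact orbits of jets}\label{ssec:contact}

Fix a controlled $\rho\ge1$, and put
\[
\mathcal J:=\KK[\eps]/(\eps)^{\rho+1},\qquad V:=\mathcal J^p,\qquad D:=\dim V.
\]
Let $G$ be the group of linear maps $F\mapsto A\cdot F(\Psi)$ of $V$, where $A\in\GL_p(\mathcal J)$ and $\Psi\in\mathcal J^n$ satisfies $\Psi\equiv\eps$ modulo $(\eps)^2$.
The coefficients of $A$ and $\Psi$ identify $G$ with an open subset of an affine space, and the action is polynomial in them.
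The substitutions $\Psi$ form a unipotent subgroup $U$.

\begin{lemma}\label{lem:contact}
There is a controlled $D_0$ such that the following hold over every algebraically closed extension $L$ of $\KK$.
\begin{enumerate}
\item For two distinct $G$-orbits, some polynomial of degree at most $D_0$ vanishes on one of them and not identically on the other.
\item If $y$ is not tangent to $Gv$ at $v$, some polynomial $\Theta$ of degree at most $D_0$ vanishes on $Gv$ and satisfies $d\Theta_v(y)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=\dim\mathcal J$.
The Macaulay matrix of $F\in V$ has rows $\eps^\alpha F_i$, and its columns are ordered by increasing degree.
Its row space is the ideal generated by the entries of $F$.
The ranks of its initial blocks of columns are $G$-invariant.
If one of these ranks differs for two orbits, then a minor proves (1).
So in (1) we may assume that the pivot columns agree.

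Let $v$ have rank $k$, and let $\ech(v)$ be the $k\times q$ reduced echelon form of its Macaulay matrix.
The unipotent group $U'\times U$ acts linearly on $k\times q$ matrices, where $U'$ consists of the upper unitriangular row operations.
For $F\in Gv$, the matrix $\ech(F)$ lies in the orbit $O$ of $\ech(v)$.
By Theorem~\ref{thm:unipotent}, the ideal of $O$ is generated by polynomials $\Theta_i$ of degree at most $e:=q^4$.

For a $k\times k$ minor $\mu$ in the pivot columns, let $\ech_\mu(F)$ be the corresponding $k$ rows multiplied by the inverse of the corresponding submatrix.
Let $\mathcal E$ consist of the $(k+1)$-minors of the Macaulay matrix and the polynomials $\mu^{e+1}\Theta_i(\ech_\mu(F))$.
These have controlled degree and vanish on $Gv$.

Let $\Lambda$ be $L$ or $L[\sigma]/(\sigma^2)$.
Suppose that $F\in V(\Lambda)$ satisfies $\mathcal E$ and that some $\mu(F)$ is a unit.
Then the rows of $\ech_\mu(F)$ are a basis of the ideal of $F$, and $\ech_\mu(F)\in O(\Lambda)$.
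The orbit map is smooth, so this point lifts to $(U'\times U)(\Lambda)$.
Therefore $F$ and $v(\Psi)$ generate the same ideal for some $\Psi\in U(\Lambda)$, and so $F\in G(\Lambda)v$.
Taking $\Lambda=L$ proves (1), and taking $F=v+\sigma y$ proves (2).
\end{proof}

\subsection{Orbits in families}

We also have to bound how these equations depend on parameters.
We use Siegel's lemma, in the way familiar from transcendence theory.
First note a pigeonhole fact:
\begin{enumerate}
\item[($*$)] If $H$ is nondecreasing with $1\le H(e)\le(e+1)^k$, and $h\ge1$, then $H(e+h)<\frac32H(e)$ for some $e$ bounded by a polynomial in $k$ and $h$.
\end{enumerate}
Indeed, otherwise $(3/2)^j\le(jh+1)^k$ for $j$ a large constant times $k^2h$, which is false.

\begin{lemma}\label{lem:siegel}
Let $Y\subseteq\Aff^k$ be irreducible.
Let $\alpha\ne0$ be a matrix over $\KK[Y]$ with entries of degree at most $h$.
Let $\beta$ be a matrix with the same number of columns over an extension of $\KK(Y)$.
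Suppose that $\rank\binom\alpha\beta\ge\frac32\rank\alpha$.
Then there is a vector $y$ over $\KK[Y]$ with $\alpha y=0$ and $\beta y\neq0$, whose degree is bounded by a polynomial in $k$ and $h$.
\end{lemma}

\begin{proof}
Keep only a maximal set of independent columns of $\binom\alpha\beta$.
Then $\alpha y=0$ amounts to at most $\rank\alpha$ equations in at least $\frac32\rank\alpha$ unknowns, and any nonzero solution has $\beta y\ne0$.
Let $H(e)$ be the dimension of the space of elements of $\KK[Y]$ of degree at most $e$, and choose $e$ by ($*$).
For $y$ of degree at most $e$, the resulting $\KK$-linear system has more unknowns than equations.
\end{proof}

The bound does not involve the degree of $Y$, which will be important.

Let $\OO\supseteq\KK$ be the valuation ring of a complete field $\FF$ with a real valuation $\nu$.
The valuation of a tuple is the minimum of the valuations of its entries.
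We recall Hensel's lemma.
Suppose that $r$ polynomials over $\OO$ have valuation at least $M$ at an integral point, and that some $r\times r$ Jacobian minor has valuation $\mu<M/2$ there.
Then they have a common zero that differs from this point by a vector of valuation at least $M-\mu$.

\begin{proposition}\label{prop:family}
Let $k$ be controlled, let $v,w\colon\Aff^k\to V$ be polynomial maps of controlled degree, and let $Y\subseteq\Aff^k$ be irreducible.
There is a polynomial $\theta$ on $\Aff^k$, not identically zero on $Y$ and of controlled degree independent of $Y$, with the following property.
If $\pi\in Y(\OO)$, $\gamma\in G(\OO)$ and
\[
\nu\bigl(\gamma v(\pi)-w(\pi)\bigr)\ge M>3\nu(\theta(\pi)),
\]
then $\gamma_0v(\pi)=w(\pi)$ for some $\gamma_0\in G(\OO)$ with $\nu(\gamma_0-\gamma)\ge M/2$.
\end{proposition}

\begin{proof}
Let $L$ be an algebraic closure of $\KK(Y)$, and regard $v,w$ as points of $V(L)$.
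On polynomials $\Theta$ of degree at most $e$ on $V$, consider the linear map
\[
\alpha_v\colon\Theta\longmapsto\bigl(\gamma\mapsto\Theta(\gamma v)\bigr)\in L[G].
\]
Its rank $H_v(e)$ is the affine Hilbert function of the closure of $Gv$.
Define $\alpha_w$ and $H_w$ in the same way.
Applying ($*$) to $H_vH_w$, we find a controlled $e$ with
\[
H_v(e)\le2H_v(e-D_0),\qquad H_w(e)\le2H_w(e-D_0).
\]
With respect to bases defined over $\KK$, the matrices of $\alpha_v$ and $\alpha_w$ have entries of controlled degree in $\KK[Y]$.
Call $\Theta$ \emph{small} if it has degree at most $e$ and its coefficients are elements of $\KK[Y]$ of controlled degree.
Composing with an element of $G(\KK)$ preserves this property.

\emph{Case 1: $Gv\neq Gw$.}
Let $\Theta_0$ be as in Lemma~\ref{lem:contact}(1), and say that it vanishes on $Gv$.
Since $L[G]$ is a domain, the multiples of $\Theta_0$ show that
\[
\rank\tbinom{\alpha_v}{\alpha_w}\ge H_v(e)+H_w(e-D_0)\ge\tfrac32\min(H_v(e),H_w(e)).
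\]
By Lemma~\ref{lem:siegel}, some small $\Theta$ vanishes on one of the orbits and not on the other.
As $G(\KK)$ is dense in $G$, we may arrange that $\Theta$ vanishes on $Gv$ and $\theta:=\Theta(w)\neq0$, or the same with $v$ and $w$ exchanged.
In both situations $\nu(\gamma v(\pi)-w(\pi))\ge M$ forces $\nu(\theta(\pi))\ge M$.
So the hypothesis of the proposition never holds.

\emph{Case 2: $Gv=Gw$.}
Suppose that $y$ is not tangent to $Gw$ at $w$, and put $\beta(\Theta):=(\gamma\mapsto d\Theta_{\gamma w}(\gamma y))$.
Take $\Theta_0$ from Lemma~\ref{lem:contact}(2).
Then $\alpha_w(\Theta_0Q)=0$ and $\beta(\Theta_0Q)=\beta(\Theta_0)\alpha_w(Q)$ for all $Q$, with $\beta(\Theta_0)\neq0$.
Hence $\rank\binom{\alpha_w}{\beta}\ge\frac32H_w(e)$.
Using Lemma~\ref{lem:siegel} and translating by $G(\KK)$, we get a small $\Theta$ that vanishes on $Gw$ and has $d\Theta_w(y)\ne0$.

Consequently there are small $\Theta_1,\dots,\Theta_m$ vanishing on $Gw$, with $m=\operatorname{codim}Gw$, whose Jacobian at $w$ has a nonzero $m\times m$ minor $\theta_1$.
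Let $\mathcal A$ be the set of coordinates of $V$ not used by this minor.
The tangent space of $Gw$ at $w$ projects isomorphically to the coordinates in $\mathcal A$.
So the Jacobian of $\gamma\mapsto(\gamma w)_{\mathcal A}$ at the identity has a nonzero minor $\theta_2$ of size $|\mathcal A|$.
Put $\theta:=\theta_1\theta_2$, and specialize everything at $\pi$.

By Hensel's lemma there is $\gamma'\in G(\OO)$ with $(\gamma'w)_{\mathcal A}=(\gamma v)_{\mathcal A}$ and $\nu(\gamma'-1)\ge M-\nu(\theta_2)$.
The points $\gamma'w$ and $\gamma v$ are common zeros of the $\Theta_i$, and they agree in the coordinates $\mathcal A$.
Both differ from $w$ by vectors of valuation greater than $\nu(\theta_1)$.
Their difference, restricted to the other coordinates, is thus killed by a square matrix whose determinant has valuation $\nu(\theta_1)<\infty$.
Hence they are equal, and we take $\gamma_0=\gamma'^{-1}\gamma$.
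\end{proof}

\section{Lifting isomorphisms via Noetherian operators}\label{sec:estimate}

The goal of this section is the following estimate.

\begin{theorem}\label{thm:quadratic}
There are controlled $N_0$ and $b$ with the following property.
Let $\varphi$ be an automorphism of $\hR$, let $A\in\GL_p(\hR)$, and let $N\ge N_0$.
If $h:=A\cdot f(\varphi)-g$ lies in $\mm^N\hR^p$, then
\[
h\in T(g)+\mm^{2N-b}\hR^p.
\]
\end{theorem}

The conclusion is a linear condition on a truncation of $h$, so we may assume that $\KK$ is algebraically closed.
We may also assume that the coordinates are general with respect to the primes in $\Ass(R^p/T)$.

Fix a controlled $\rho$ as in Proposition~\ref{prop:NO}, and take it large enough that
\begin{equation}\label{eq:AR}
T(F)\cap(\eps)^\rho L[[\eps]]^p\subseteq(\eps)\,T(F)
\end{equation}
for every field $L\supseteq\KK$ and every $F\in L[\eps]^p$ of degree at most $d$.
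This is possible by Lemma~\ref{lem:AR}.
Property \eqref{eq:AR} is invariant under changes of coordinates and invertible matrices.
We use this $\rho$ in Section~\ref{ssec:contact}.

\subsection{Generic points near the origin}\label{ssec:points}

Fix $P\in\Ass(R^p/T)$ with $P\subsetneq\mm$.
Let $e=\deg P$, $r=\dim S$ and $t=(x_1,\dots,x_r)$.
As the coordinates are general, $S$ is finite of degree $e$ over $\KK[t]$, and $\mm\hS$ is integral over $(t)\hS$.
A general linear form $\zeta$ is a primitive element.
Its minimal polynomial $\chi(t,Z)$ is monic in $Z$ and has total degree $e$.
Put $\sigma_P:=\chi_Z(t,\zeta)\in S\setminus\{0\}$.

Let $\nu$ be the order valuation of $\KK[[t]]$.
Extend it to a complete algebraically closed field $\FF$, with valuation ring $\OO$.
There are $e$ points $\xi\in\VV(P)(\FF)$ whose first $r$ coordinates are $t$.
They lie in $\OO^n$, and evaluation at any of them embeds $S$ in $\OO$.
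If $\delta\in S\setminus\{0\}$ has degree at most $a$, its norm is a nonzero polynomial in $t$ of degree at most $ea$.
Therefore
\begin{equation}\label{eq:norm}
\nu(\delta(\xi))\le ea.
\end{equation}
Taking $\delta=\sigma_P$ shows that two distinct points satisfy $\nu(\xi-\xi')\le e^2$.

We call $\xi$ \emph{central} if $\nu(\xi)>0$.
Evaluation at a central point extends to $\hS$, and $\nu(\xi)\ge1$ because $\mm\hS$ is integral over $(t)\hS$.
The next lemma is the classical trace argument for the conductor; compare \cite{LS}.

\begin{lemma}\label{lem:trace}
Let $s$ be an integer and $y\in\hS$.
If $\nu(y(\xi))\ge s$ for all central $\xi$, then $\sigma_Py\in\mm^s\hS$.
\end{lemma}

\begin{proof}
The ring $\hS$ is a direct factor of $S':=S\otimes_{\KK[t]}\KK[[t]]$, which is finite and torsion-free over $\KK[[t]]$.
Extend $y$ by zero to the other factors, so that $\nu(y(\xi))\ge s$ at all $e$ points.
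Write $\chi(t,Z)=(Z-\zeta)\sum_jc_jZ^j$ with $c_j\in S$.
Lagrange interpolation gives $\sigma_Py=\sum_j\Tr(yc_j)\zeta^j$.
Each trace lies in $\KK[[t]]$ and has valuation at least $s$.
\end{proof}

We also need a \L ojasiewicz inequality, proved by projection as in \cite{JKS}.

\begin{lemma}\label{lem:loj}
Let $Y\subseteq\Aff^k$ be an irreducible variety over $\KK$ of degree at most $a$.
Let $\pi\in\OO^k$ have first $r$ coordinates $t$, and suppose that every polynomial vanishing on $Y$ has valuation at least $M>a$ at $\pi$.
Then there is $\pi'\in Y(\OO)$ with first $r$ coordinates $t$ and $\nu(\pi'-\pi)\ge M/a-1$.
\end{lemma}

\begin{proof}
A nonzero polynomial in $t$ of degree at most $a$ has valuation at most $a$.
By (B1), $Y$ therefore dominates $\Aff^r$.
Choose linear forms $\lambda=(\lambda_1,\dots,\lambda_m)$ over $\KK$ that define a finite surjection from the generic fiber of $Y\to\Aff^r$ onto $\Aff^m_{\KK(t)}$.
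Let $\pi_j\in Y(\FF)$ be the finitely many points with first coordinates $t$ and with $\lambda(\pi_j)=\lambda(\pi)$.
Since $\KK$ is infinite, there is a linear form $\lambda_0$ over $\KK$ with $\nu(\lambda_0(\pi_j-\pi))=\nu(\pi_j-\pi)$ for all $j$.

The closure of the image of $Y$ under $(t,\lambda,\lambda_0)$ is a hypersurface, with an irreducible equation $Q$ of degree at most $a$.
By finiteness, the leading coefficient of $Q$ in the last variable lies in $\KK[t]$, and the roots of $Q(t,\lambda(\pi),Z)$ are the values $\lambda_0(\pi_j)$.
Evaluating at $Z=\lambda_0(\pi)$ gives $M\le a+a\max_j\nu(\pi_j-\pi)$.
\end{proof}

\subsection{From approximate to exact jets}

Fix a central point $\xi$.
Let $u=(\Phi,A)$ denote the tuple of coefficients of a vector $\Phi\in\FF[\eps]^n$ and a matrix $A\in\FF[\eps]^{p\times p}$, both of degree at most $\rho$.
The constant term of $\Phi$ is arbitrary.
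Consider the polynomial map with coefficients in $\OO$ given by
\[
E(u):=A\cdot f(\Phi)-g(\xi+\eps)\bmod(\eps)^{\rho+1}.
\]
We call $u$ \emph{admissible} if its entries lie in $\OO$, and both $A(0)$ and the Jacobian $\Phi'(0)$ are invertible over $\OO$.
This property is preserved by perturbations of positive valuation.

The number of unknowns is doubly exponential.
We run Greenberg's induction \cite{Greenberg} on only $2n+n^2$ variables, and leave the others to Proposition~\ref{prop:family}.

\begin{proposition}\label{prop:rough}
There is a controlled $a$ with the following property.
If $u$ is admissible and $\nu(E(u))\ge M\ge a^2$, then there is an admissible $u_0$ with $E(u_0)=0$ and $\nu(u_0-u)\ge M/a$.
\end{proposition}

\begin{proof}
Let $k=2n+n^2$, and write points of $\Aff^k$ as $\pi=(x,z,\ell)$, where $\ell$ is an $n\times n$ matrix.
Define maps to $V$ by
\[
v(\pi):=f(z+\ell\eps),\qquad w(\pi):=g(x+\eps).
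\]
Write $\Phi=z+\ell\Psi$, with $z=\Phi(0)$ and $\ell=\Phi'(0)$.
Then $\gamma=(A,\Psi)$ lies in $G(\OO)$, and $E(u)=\gamma v(\pi)-w(\pi)$ for $\pi=(\xi,z,\ell)$.

Start with $Y=\VV(P)\times\Aff^{n+n^2}$.
At each stage we have an irreducible variety $Y$ and a point $\pi\in Y(\OO)$ with first $r$ coordinates $t$, such that $\nu(\gamma v(\pi)-w(\pi))\ge M$.
Let $\theta$ be the polynomial attached to $Y$ by Proposition~\ref{prop:family}.
If $M>3\nu(\theta(\pi))$, that proposition gives an exact solution $(\pi,\gamma_0)$, and we stop.

Otherwise, let $\mathfrak a$ be generated by $\theta$ and the equations of $Y$ from (B1).
All elements of $\mathfrak a$ have valuation at least $M/3$ at $\pi$, so $\mathfrak a$ is a proper ideal.
Suppose that $\deg Y$ is controlled.
By (B1) and (B2), $\mathfrak a$ contains a product of a controlled number of its minimal primes, with repetitions.
So there is a component $Y'$ of $Y\cap\VV(\theta)$ whose equations all have valuation at least $M$ divided by a controlled number.
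Lemma~\ref{lem:loj} then gives a controlled $a_1$ and a point $\pi'\in Y'(\OO)$, with first coordinates $t$, such that $\nu(\pi'-\pi)\ge M/a_1$, provided that $M\ge a_1$.
We continue with $Y'$, $\pi'$ and $M/a_1$.

The dimension drops at each stage, so there are at most $k+1$ stages.
Since the bound on $\deg\theta$ is independent of $Y$, each stage multiplies $\deg Y$ by at most one fixed controlled number.
As $k$ is polynomial in $n$, all the degrees are controlled, and one controlled $a_1$ serves for all stages.
Take $a>2a_1^k+e^2$.
The final solution differs from the initial one by a vector of valuation at least $M/a>e^2$.
Its $x$-component is a point of $\VV(P)$ above $t$, and therefore equals $\xi$.
\end{proof}

\subsection{The quadratic estimate}

We now study $E$ near an exact solution.
The smoothness statement below is a finite-order version of the smoothness of isosingular loci \cite{Ephraim}.

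\begin{lemma}\label{lem:smooth}
Let $u_0$ be admissible with $E(u_0)=0$.
\begin{enumerate}
\item Modulo $(\eps)^\rho$, the image of $dE(u_0)$ is the column span of $\Gamma_P(\xi)$.
\item The scheme $\{E=0\}$ is smooth over $\FF$ at $u_0$.
\item The nonzero elementary divisors of $dE(u_0)$ have valuation at most a controlled integer $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u_0=(\Phi,A)$ and $F:=A\cdot f(\Phi)$, so that $F\equiv g(\xi+\eps)$ modulo $(\eps)^{\rho+1}$.
The vector $F$ is contact equivalent to $f(\Phi(0)+\eps)$, so it satisfies \eqref{eq:AR} over $\FF$.
By admissibility, every tangent vector at $u_0$ has the form $(\eta\Phi,\DD A)$ for an operator $\DD=\eta+B$ as in the definition of $T(F)$.
The differential sends this vector to $\DD F$.
The same holds with coefficients in $\OO$.
Hence the image $\Lambda\subseteq\OO^D$ of $dE(u_0)$ is $T(F)$ modulo $(\eps)^{\rho+1}$.
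This proves (1).

(2) Take a vector in the kernel, so that $\DD F\in(\eps)^{\rho+1}$.
By \eqref{eq:AR} we can write $\DD=\DD_1+\DD_2$, where $\DD_1F=0$ and the coefficients of $\DD_2$ lie in $(\eps)$.
Then $\DD_2$ preserves the powers of $(\eps)$.
With a formal parameter $\sigma$, we get
\[
e^{\sigma\DD_2}e^{\sigma\DD_1}F\equiv F\pmod{(\eps)^{\rho+1}}.
\]
By the Leibniz rule, the left side equals $A_\sigma\cdot f(\Phi_\sigma)$, where $A_\sigma=e^{\sigma\DD_2}e^{\sigma\DD_1}A$ and $\Phi_\sigma=e^{\sigma\eta_2}e^{\sigma\eta_1}\Phi$, and $\eta_i$ is the vector field part of $\DD_i$.
So every tangent vector is tangent to a formal arc in $\{E=0\}$.
The tangent cone is then the whole tangent space, which proves smoothness.

(3) Let $\overline\Lambda$ be $T(F)$ modulo $(\eps)^\rho$, and let $\Lambda_0\subseteq\Lambda$ be $T_0(F)$ modulo $(\eps)^{\rho+1}$, both with coefficients in $\OO$.
These two modules depend only on $g(\xi+\eps)$.
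They are column spans of matrices over $S$ of controlled size and degree, evaluated at $\xi$.
Let $\overline\delta$ and $\delta_0$ be nonzero minors of maximal size of these two matrices.
By \eqref{eq:norm} their valuations are controlled.
By Cramer's rule, they multiply the integral vectors of $\FF\overline\Lambda$ into $\overline\Lambda$, and those of $\FF\Lambda_0$ into $\Lambda_0$, respectively.

Now let $y\in\FF\Lambda\cap\OO^D$.
There is $y_1\in\Lambda$ such that $y_2:=\overline\delta y-y_1$ vanishes modulo $(\eps)^\rho$.
By \eqref{eq:AR} we have $y_2\in\FF\Lambda_0$, and so $\delta_0y_2\in\Lambda_0$.
Thus $\delta_0\overline\delta y\in\Lambda$.
\end{proof}

\begin{proposition}\label{prop:sharp}
If $u$ is admissible and $\nu(E(u))\ge M$, with $M$ beyond a controlled bound, then
\[
\nu\bigl(\Pi_P(\xi)\,(E(u)\bmod(\eps)^\rho)\bigr)\ge2M-2\mu.
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:rough} there is an admissible zero $u_0$ with $\nu(u-u_0)\ge\mu+1$.
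After invertible linear changes over $\OO$ in the source and target, $dE(u_0)$ is diagonal.
Its nonzero entries $\lambda_1,\dots,\lambda_m$ have valuation at most $\mu$.
Put $\varpi:=x_1^{\mu+1}\in\KK[t]$, so that $\nu(\varpi)=\mu+1$.
Split the source coordinates as $(y,y')$, with $y$ the first $m$.
Then
\[
E_i\bigl(u_0+\varpi(y,y')\bigr)=\varpi\lambda_i\bigl(y_i+Q_i(y,y')\bigr)\qquad(i\le m),
\]
where the $Q_i$ have order at least $2$ and coefficients of valuation at least $1$.

By the contraction principle, the equations $y+Q(y,y')=0$ have a unique solution $y=\psi(y')$ with $\psi(0)=0$.
It is given by power series converging on integral points.
By Lemma~\ref{lem:smooth}(2), the formal germs of $\{E=0\}$ and $\{E_1=\dots=E_m=0\}$ at $u_0$ are smooth of the same dimension, so they coincide.
Hence $E(u_0+\varpi(\psi(y'),y'))$ is the zero power series, and it vanishes for all integral $y'$.

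Write $u=u_0+\varpi(y,y')$ and put $u_1:=u_0+\varpi(\psi(y'),y')$, which is an admissible zero of $E$.
Since $\nu(y-\psi(y'))=\nu(y+Q(y,y'))$, we have $\nu(u-u_1)\ge M-\mu$.
By Taylor's formula, $E(u)$ and $dE(u_1)(u-u_1)$ differ by a vector of valuation at least $2M-2\mu$.
Finally, $\Pi_P(\xi)$ kills the image of $dE(u_1)$ modulo $(\eps)^\rho$, by Lemma~\ref{lem:smooth}(1) and \eqref{eq:cramer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Let $P\subsetneq\mm$ be an associated prime and let $\xi$ be a central point.
Let $u$ be the truncation of $(\varphi(\xi+\eps),A(\xi+\eps))$.
It is admissible, and $E(u)$ is the truncation of $h(\xi+\eps)$.
As $\nu(\xi)\ge1$, we have $\nu(E(u))\ge N-\rho$.
By Proposition~\ref{prop:sharp}, the entries of $\Pi_P\tau_P(h)$ have valuation at least $2(N-\rho-\mu)$ at every central point.
By Lemma~\ref{lem:trace}, the entries of $\sigma_P\Pi_P\tau_P(h)$ lie in $\mm^{2(N-\rho-\mu)}\hS$.

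For the remaining primes take $\sigma_P=1$.
If $P=\mm$ then $\tau_P(h)=0$ for $N\ge\rho$, and if $P\not\subseteq\mm$ then $\hS=0$.
Lemma~\ref{lem:detect} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c_1$ be the constant of Lemma~\ref{lem:AR} for $T(g)$, and put $c:=\max(N_0,b+1,2c_1+2)$.
An isomorphism modulo $\mm^N$, with $N=s+c$, gives $F=A\cdot f(\varphi)=g+h$ with $h\in\mm^N\hR^p$.
By Theorem~\ref{thm:quadratic}, $h$ is congruent modulo $\mm^{N+1}$ to an element of $T(g)\cap\mm^N\hR^p$.
By Lemma~\ref{lem:AR}, this element is $(\eta+B)g$, where the coefficients $\eta_i$ and the entries of $B$ lie in $\mm^{N-c_1}$.
Since $2(N-c_1)\ge N+1$,
\[
(1-B)\cdot F(x_1-\eta_1,\dots,x_n-\eta_n)\equiv g+h-(\eta+B)g\equiv g\pmod{\mm^{N+1}}.
\]
We have obtained a solution modulo $\mm^{N+1}$ by changing $\varphi$ and $A$ by terms in $\mm^{N-c_1}$.
On iterating, the corrections tend to zero.
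The limit satisfies $A_\infty\cdot f(\varphi_\infty)=g$ and $\varphi_\infty\equiv\varphi$ modulo $\mm^s$.
So $c$ is a lifting order, and so is every larger integer.
\end{proof}

\begin{remark}
For $\KK=\mathbb C$ or $\mathbb R$, Artin's theorem \cite{Artin68} applied to $A\cdot f(\varphi)=g$ shows that the lifted isomorphism can be chosen convergent.
Thus two algebraic germs are analytically isomorphic if and only if a change of coordinates identifies their local dual spaces truncated at order $d^{2^{Cn}}$.
\end{remark}

\section{Lower bounds and complexity}\label{sec:complexity}

We finish by showing that the double exponential is necessary.
Both lower bounds come from the constructions of Mayr and Meyer, transferred to the local ring by means of an element of the local dual space.

\begin{lemma}\label{lem:binomial}
Let $I\subseteq\mm$ be generated by differences of monomials.
Let $y$ be a monomial whose class $[y]$, in the congruence on monomials defined by $I$, is finite.
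Then $y\notin I\hR$.
Moreover, for a monomial $y'$, we have $y-y'\in I\hR$ if and only if $y'\in[y]$.
\end{lemma}

\begin{proof}
Summing the coefficients of the monomials in $[y]$ is a continuous linear functional on $\hR$ that vanishes on $I$.
It takes the value $1$ on $y$, and also on $y-y'$ when $y'\notin[y]$.
\end{proof}

A surjective endomorphism of a Noetherian ring is injective.
So for $I\subseteq J$, the rings $\hR/I\hR$ and $\hR/J\hR$ are isomorphic only if $I\hR=J\hR$.

\begin{proposition}\label{prop:lower}
For all $k\ge1$ and $e\ge2$ there are ideals $I,J$ in $O(k)$ variables, generated in degree at most $e+3$, which are equal modulo $\mm^{e^{2^k}}$ and have non-isomorphic completions.
\end{proposition}

\begin{proof}
Let $I$ be the Mayr--Meyer ideal of level $k$ and exponent $e$; see \cite[Lemmas 6 and 8]{MM} for $e=2$ and \cite[\S2]{BS} in general.
It is generated by differences of monomials of degree at most $e+3$ in $O(k)$ variables.
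Among these variables are $\mathsf S,\mathsf F,\mathsf C,\mathsf B$ with the following property: the monomials of $[\mathsf{SC}]$ that are divisible by $\mathsf S$ or $\mathsf F$ are exactly $\mathsf{SC}$ and $\mathsf{FC}\mathsf B^{e^{2^k}}$.

If the class $[\mathsf{SC}]$ were infinite, Dickson's lemma would give members $y$ and $yy'$ with $y'\ne1$.
Then $\mathsf{SC}y'$ would be a member, which is a contradiction.
So $\mathsf{SC}\notin I\hR$ by Lemma~\ref{lem:binomial}, while $\mathsf{SC}\in I+\mm^{e^{2^k}}$.
Take $J=I+(\mathsf{SC})$.
\end{proof}

\begin{corollary}\label{cor:complexity}
Let $\KK=\mathbb C$ or $\mathbb R$.
Given generators with rational coefficients for ideals $I,J\subseteq\mm$, one can decide in doubly exponential space whether they define analytically isomorphic germs.
This problem is $\mathsf{EXPSPACE}$-hard.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} and \cite{Artin68}, it suffices to decide whether $A\cdot f(\varphi)\equiv g$ modulo $\mm^c$ has a solution with $\varphi$ and $A$ invertible, where $c=d^{2^{Cn}}$.
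Introducing unknowns for the intermediate products turns this into a system of quadratic equations of doubly exponential size.
Solvability of such a system over $\mathbb R$, and hence over $\mathbb C$, is decidable in space polynomial in its size \cite{Canny}.

The word problem ``is $y'\in[y]$?'' for finitely presented commutative semigroups is $\mathsf{EXPSPACE}$-hard even when $[y]$ is finite \cite{MM,KM}.
Finiteness implies that the corresponding binomial ideal $I$ lies in $\mm$, and we may assume $y,y'\neq1$.
By Lemma~\ref{lem:binomial}, $y'\in[y]$ if and only if $I$ and $I+(y-y')$ define isomorphic germs.
\end{proof}

\begin{remark}
The order of truncation is settled by Theorem~\ref{thm:main} and Proposition~\ref{prop:lower}, up to the constant $C$.
The two bounds in Corollary~\ref{cor:complexity}, on the other hand, differ by one exponential, and we do not know whether the problem lies in $\mathsf{EXPSPACE}$.
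Characteristic $0$ is used in Theorem~\ref{thm:unipotent} and Lemma~\ref{lem:smooth}, and we make no claim in positive characteristic.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Artin68} M.~Artin, On the solutions of analytic equations, \emph{Invent. Math.} 5 (1968).
\bibitem{Artin69} M.~Artin, Algebraic approximation of structures over complete local rings, \emph{Publ. Math. IH\'ES} 36 (1969).
\bibitem{BM} D.~Bayer and D.~Mumford, What can be computed in algebraic geometry?, in \emph{Computational algebraic geometry and commutative algebra}, Cambridge Univ. Press, 1993.
\bibitem{BS} D.~Bayer and M.~Stillman, On the complexity of computing syzygies, \emph{J. Symbolic Comput.} 6 (1988).
\bibitem{BDLD} J.~Becker, J.~Denef, L.~Lipshitz and L.~van den Dries, Ultraproducts and approximation in local rings I, \emph{Invent. Math.} 51 (1979).
\bibitem{Canny} J.~Canny, Some algebraic and geometric computations in PSPACE, \emph{Proc. STOC}, 1988.
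\bibitem{CCR} J.~Chen and Y.~Cid-Ruiz, Primary decomposition of modules: a computational differential approach, \emph{J. Pure Appl. Algebra} 226 (2022).
\bibitem{CHKL} J.~Chen, M.~H\"ark\"onen, R.~Krone and A.~Leykin, Noetherian operators and primary decomposition, \emph{J. Symbolic Comput.} 110 (2022).
\bibitem{CRJ} Y.~Cid-Ruiz and J.~Jeffries, Uniformity in nonreduced rings via Noetherian operators, arXiv preprint, 2024.
\bibitem{CRS} Y.~Cid-Ruiz and B.~Sturmfels, Primary decomposition with differential operators, \emph{Int. Math. Res. Not.} (2023).
\bibitem{CS} S.~D.~Cutkosky and H.~Srinivasan, Equivalence and finite determinancy of mappings, \emph{J. Algebra} 188 (1997).
\bibitem{vdD} L.~van den Dries, Isomorphism of complete local noetherian rings and strong approximation, \emph{Proc. Amer. Math. Soc.} 136 (2008).
\bibitem{Dube} T.~Dub\'e, The structure of polynomial ideals and Gr\"obner bases, \emph{SIAM J. Comput.} 19 (1990).
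\bibitem{Ephraim} R.~Ephraim, Isosingular loci and the Cartesian product structure of complex analytic singularities, \emph{Trans. Amer. Math. Soc.} 241 (1978).
\bibitem{Greenberg} M.~J.~Greenberg, Rational points in Henselian discrete valuation rings, \emph{Publ. Math. IH\'ES} 31 (1966).
\bibitem{GP} G.-M.~Greuel and T.~H.~Pham, Finite determinacy of matrices and ideals, arXiv:1708.02442.
\bibitem{Heintz} J.~Heintz, Definability and fast quantifier elimination in algebraically closed fields, \emph{Theoret. Comput. Sci.} 24 (1983).
\bibitem{Hermann} G.~Hermann, Die Frage der endlich vielen Schritte in der Theorie der Polynomideale, \emph{Math. Ann.} 95 (1926).
\bibitem{HS} R.~H\"ubl and I.~Swanson, Equivalence of curve singularities and delta-invariants, arXiv:2608.18344.
\bibitem{JKS} S.~Ji, J.~Koll\'ar and B.~Shiffman, A global \L ojasiewicz inequality for algebraic varieties, \emph{Trans. Amer. Math. Soc.} 329 (1992).
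\bibitem{Kollar} J.~Koll\'ar, Sharp effective Nullstellensatz, \emph{J. Amer. Math. Soc.} 1 (1988).
\bibitem{KM} U.~Koppenhagen and E.~W.~Mayr, An optimal algorithm for constructing the reduced Gr\"obner basis of binomial ideals, and applications to commutative semigroups, \emph{J. Symbolic Comput.} 31 (2001).
\bibitem{Lascar} D.~Lascar, Caract\`ere effectif des th\'eor\`emes d'approximation d'Artin, \emph{C. R. Acad. Sci. Paris} 287 (1978).
\bibitem{Lazard} D.~Lazard, Gr\"obner bases, Gaussian elimination and resolution of systems of algebraic equations, \emph{Proc. EUROCAL}, 1983.
\bibitem{Lazarsfeld} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem{LS} J.~Lipman and A.~Sathaye, Jacobian ideals and a theorem of Brian\c con--Skoda, \emph{Michigan Math. J.} 28 (1981).
\bibitem{Mather} J.~Mather, Stability of $C^\infty$ mappings III: finitely determined map-germs, \emph{Publ. Math. IH\'ES} 35 (1968).
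\bibitem{MM} E.~W.~Mayr and A.~R.~Meyer, The complexity of the word problems for commutative semigroups and polynomial ideals, \emph{Adv. Math.} 46 (1982).
\bibitem{Mumford} D.~Mumford, Varieties defined by quadratic equations, in \emph{Questions on algebraic varieties}, C.I.M.E., 1970.
\bibitem{OT} T.~Ohsawa and K.~Takegoshi, On the extension of $L^2$ holomorphic functions, \emph{Math. Z.} 195 (1987).
\bibitem{RondLin} G.~Rond, Sur la lin\'earit\'e de la fonction de Artin, arXiv:math/0412284.
\bibitem{RondSurvey} G.~Rond, Artin approximation, arXiv:1506.04717.

\end{thebibliography}

\end{document}
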